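\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Edge counts of induced subgraphs and the Erd\H{o}s--McKay problem beyond Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u(G)$ be the largest integer such that $G$ has induced subgraphs with $0,1,\dots,u(G)$ edges. Kwan, Sah, Sauermann and Sawhney proved that $u(G)=(1-o(1))e(G)$ if $G$ has $n$ vertices and no clique or independent set of size $C\log_2 n$. We prove the same conclusion whenever all cliques and independent sets have size $o(n)$. This hypothesis is best possible, and the result confirms a conjecture of Alon, Krivelevich and Sudakov up to the value of a constant. Under the original hypothesis we also determine the error term: the largest possible value of $e(G)-u(G)$ has order $C^{1/3}n^{5/3}/(\log n)^{1/3}$.
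\end{abstract}

\maketitle

\section{Introduction}

A set of vertices is \emph{homogeneous} if it spans all possible edges or none. Write $\hom(G)$ for the size of the largest homogeneous set in a graph $G$. Erd\H{o}s and Szekeres~\cite{ES35} showed that $\hom(G)\ge\frac12\log_2n$ for all $n$-vertex graphs, and Erd\H{o}s~\cite{Erd47} showed that most of them satisfy $\hom(G)<2\log_2n$. A graph with $\hom(G)<C\log_2n$ is called \emph{$C$-Ramsey}. Starting with Erd\H{o}s and Szemer\'edi~\cite{ES72}, many authors have asked which features of random graphs are forced by a small value of $\hom(G)$.

This paper concerns one such feature. Say that $G$ \emph{attains} an integer $x$ if some induced subgraph has exactly $x$ edges, and let $u(G)$ be the largest integer such that $G$ attains all of $0,1,\dots,u(G)$. Erd\H{o}s and McKay (see~\cite{Erd92}) conjectured that $u(G)=\Omega_C(n^2)$ for $C$-Ramsey graphs. Calkin, Frieze and McKay~\cite{CFM92} settled the case of random graphs. Alon, Krivelevich and Sudakov~\cite{AKS03} proved the bound $n^{\Omega_C(1)}$. Narayanan, Sahasrabudhe and Tomon~\cite{NST} and then Kwan and Sudakov~\cite{KS20} bounded the number of attained values, and Long and Ploscaru~\cite{LP} proved a bipartite analogue. The conjecture was resolved by Kwan, Sah, Sauermann and Sawhney~\cite[Theorem~1.1]{KSSS}, who showed that $C$-Ramsey graphs satisfy $u(G)=(1-o(1))e(G)$.

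Alon, Krivelevich and Sudakov~\cite{AKS03} had conjectured that a far weaker hypothesis is enough for a linear bound, namely that $\hom(G)\le n/4$ implies $u(G)=\Omega(e(G))$. In this direction they proved that, for large $n$,
\begin{equation}\label{eq:AKS}
\hom(G)\le n/14\quad\text{implies}\quad u(G)\ge \exp\big(\Omega(\sqrt{\log n})\big).
\end{equation}
We are not aware of any later improvement. Our first result extends the theorem of \cite{KSSS} to all graphs with $\hom(G)=o(n)$.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $\eps>0$ such that every $n$-vertex graph $G$ with $\hom(G)\le\eps n$ attains all integers $x$ with $0\le x\le(1-\eta)e(G)$.
\end{theorem}

No lower bound on $e(G)$ is assumed. Taking $\eta=1/2$ gives the Alon--Krivelevich--Sudakov conjecture with a small absolute constant in place of $1/4$. We do not obtain the constant $1/4$ itself.

\begin{remark}
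The constant $\eps$ must tend to zero with $\eta$. Let $G$ be complete multipartite with parts of a fixed size $r$, so that $\hom(G)=n/r$ for large $n$. An induced subgraph on $n-k$ vertices has $\binom{n-k}2-e(\overline G)+t$ edges, where $0\le t\le kr$. For $k=\lfloor n/(4r)\rfloor$ it follows that $\binom{n-k}2-e(\overline G)-1$ is not attained. Hence $u(G)\le(1-\Omega(1/r))e(G)$.
\end{remark}

\subsection{The first missing value}
For Ramsey graphs, and more generally when $\hom(G)$ is at most a small power of $n$, we find the order of magnitude of the worst possible error term.

\begin{theorem}\label{thm:sharp}
There are absolute constants $\delta_0,K,c>0$ such that the following hold for $2\le h\le n^{\delta_0}$.
\begin{enumerate}
\item Every $n$-vertex graph with $\hom(G)\le h$ attains all integers $x$ with \[0\le x\le e(G)-K(hn^5/\log^2n)^{1/3}.\]
\item If $h\ge2\log_2n$, then some $n$-vertex graph with $\hom(G)<h$ has $u(G)\le e(G)-c(hn^5/\log^2n)^{1/3}$.
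\end{enumerate}
\end{theorem}

In particular, for $C\ge2$ and large $n$, the maximum of $e(G)-u(G)$ over $C$-Ramsey graphs is
\[\Theta\big(C^{1/3}n^{5/3}/(\log n)^{1/3}\big),\]
with absolute implied constants.

\subsection{Proof ingredients and ideas}
The proof in \cite{KSSS} is Fourier-analytic, and it estimates the probability that a random vertex subset spans exactly $x$ edges. We neither use nor recover those estimates. Instead we construct the subgraph by absorption, in the spirit of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}.

Several ingredients have precedents. Small gadgets that adjust an edge count go back to~\cite{AKS03}. Exchanging vertices is central in \cite{KSSS,KS20}, and tuples of vertices with equal degree sums appear in~\cite{KS20}. Our discrepancy estimates are variants of those of Erd\H{o}s and Spencer~\cite{ESp} and Erd\H{o}s and Pach~\cite{EP}, combined with a greedy argument in the style of~\cite{ES72}. We use the algorithm of Kleitman and Winston~\cite{KW} to pass to random subgraphs. Besides standard probabilistic estimates, the results we quote are \eqref{eq:AKS}, the Steinitz lemma, an additive energy bound in the discrete cube, and Lagrange's four-square theorem.

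\subsection{Notation}
Logarithms without a base are natural. The number $n$ is large in terms of all constants, and we omit floors and ceilings where they do not matter. For vertex sets $S,T$ we use $e(S)$, $e(S,T)$ and $\hom(S)$ with their usual meanings in $G$. We put $d_S(v)=|N(v)\cap S|$ and $d=d_{V(G)}$. For a function $w$ on the vertices, $w(S)=\sum_{v\in S}w(v)$.

The \emph{distance in $R$} between two vertices is $\dist_R(u,v)=|(N(u)\triangle N(v))\cap R|$. If no set is mentioned then $R=V(G)$. Let $\nu(B)$ be the smaller of the maximum degrees of $G[B]$ and of its complement. Greedy colouring gives
\begin{equation}\label{eq:greedy}
\hom(B)\ge |B|/(\nu(B)+1).
\end{equation}
We call $B$ \emph{thin} if $\nu(B)\le|B|/\log^{10}|B|$.

\section{Short deductions}\label{sec:deductions}

Theorems~\ref{thm:main} and~\ref{thm:sharp}(1) follow from four propositions, each treating one kind of structure. In all of them $G$ has $n$ vertices, $n$ is large, and $x,y$ are integers.

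\begin{proposition}\label{prop:balanced}
For every $0<\theta\le1/2$ there are $\delta,K>0$ with the following property. Let $Z$ be a set of at least $n/4$ vertices with $\hom(Z)\le h\le n^{1-\theta}$. Suppose that $\nu(R)\ge n^{-\delta}|R|$ for all $R\su Z$ with $|R|\ge n^{1-\theta}$. Then $G$ attains $e(G)-y$ whenever $K(hn^5/\log^2n)^{1/3}\le y\le n^{2-\theta/4}$.
\end{proposition}

\begin{proposition}\label{prop:thin}
For all $\eta,\alpha>0$ there is $\eps=\eps(\eta,\alpha)>0$ with the following property. Suppose that $G$ has a thin set $B$ such that either
\begin{enumerate}
\item[(i)] $|B|\ge\alpha n$ and $\hom(B)\le\eps n$, or
\item[(ii)] $|B|\ge n^{0.9999}$ and $\hom(B)\le n^{0.999}$.
\end{enumerate}
Then $G$ attains every $x$ with $0\le x\le(1-\eta)e(G)$.
\end{proposition}

\begin{proposition}\label{prop:diverse}
Let $J$ be a homogeneous set of at least $n^{0.999}$ vertices, all of degree at least $n^{0.999}$. Suppose that each vertex of $J$ is within distance $n^{0.2}$ of fewer than $n^{0.98}$ vertices of $J$. Then $G$ attains $e(G)-y$ whenever $n^{1.997}\le y\le2n^{1.997}$.
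\end{proposition}

\begin{proposition}\label{prop:twins}
There is $0<\alpha_0<1/100$ with the following property. Suppose that $G$ has no thin set of size at least $\alpha_0n$. Suppose also that at least $n/2$ vertices are covered by disjoint homogeneous sets of size $n^{0.98}$, in each of which all distances are at most $2n^{0.2}$. Then $G$ attains every $x$ with $n^{1.5}\le x\le e(G)-n^{1.95}$.
\end{proposition}

The next lemma lets us scale a graph down until it has slightly more than $x$ edges.

\begin{lemma}\label{lem:sample}
Fix $\alpha>0$, and suppose that $G$ has no thin set of size at least $\alpha n$. Then the vertices can be ordered so that, for every $m\ge\log^{12}n$, the first $m$ contain no homogeneous set of size more than $3\alpha m$.
\end{lemma}

\begin{proof}
Let $I$ be an independent set, and start with $A=V(G)$. While $|A|\ge\alpha n$, take a vertex $v$ of maximum degree in $G[A]$, breaking ties by a fixed rule, and remove it from $A$. If $v\in I$, record $v$ and also remove its neighbours. Each such $v$ has at least $\alpha n/\log^{10}n$ neighbours in $A$, so $O(\log^{10}n)$ vertices are recorded. The record determines the final set $A$, and $I$ lies in the union of the two. The same argument applies to cliques.

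Thus there are $\exp(O(\log^{11}n))$ sets of size less than $\alpha n$ such that every homogeneous set lies in one of them, apart from $O(\log^{10}n)$ vertices. In a random order, the first $m$ vertices include $2\alpha m$ elements of a given one of these sets with probability at most $e^{-\alpha m/3}$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Propositions~\ref{prop:balanced}--\ref{prop:twins}]
We may assume $\eta\le1/100$. Put $\alpha=\eps(\eta,\alpha_0/2)/3$, and take $\eps\le\min\{\eps(\eta,\alpha),1/14\}$ so small that $n\ge1/\eps$ is large. If $G$ has a thin set of size at least $\alpha n$, then Proposition~\ref{prop:thin} applies. Otherwise, order the vertices as in Lemma~\ref{lem:sample}.

By \eqref{eq:AKS} we may assume $x\ge\log^{100}n$. Let $G'$ be induced by the shortest initial segment with $x\le(1-\eta)e(G')$. It has $m\ge\sqrt x$ vertices, so $\hom(G')\le3\alpha m$. Proposition~\ref{prop:thin} applied to $G'$ finishes the proof unless both of the following hold.
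\begin{enumerate}
\item[(a)] $G'$ has no thin set of size at least $\alpha_0m/2$.
\item[(b)] Every thin set in $G'$ of size at least $m^{0.9999}$ contains a homogeneous set of size $m^{0.999}$.
\end{enumerate}
By (a), in each induced subgraph of $G'$, fewer than $\alpha_0m/2$ vertices have degree below $m/\log^{11}m$. In particular $e(G')=m^{2-o(1)}$, and minimality gives $\eta e(G')\le e(G')-x\le2\eta e(G')$.

Repeatedly delete a vertex of maximum degree. While at least $x$ edges remain, each deletion removes between $e(G')/m$ and $m$ edges. Put $\theta=10^{-5}$. Along the way we find graphs $G_1\supseteq G_2$ on $n_1,n_2\ge0.9m$ vertices with
\[0\le e(G_1)-x-m^{2-0.3\theta}\le m,\qquad 0\le e(G_2)-x-m^{1.997}\le m.\]
If $G_2$ has a set $Z$ of at least $m/4$ vertices with no thin subset of size at least $n_1^{1-\theta}$, then Proposition~\ref{prop:balanced} with $h=n_1^{1-\theta}$ shows that $G_1$ attains $x$.

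Otherwise, by (b), any $m/4$ vertices of $G_2$ contain a homogeneous set of size $n_2^{0.999}$. We now cover vertices of $G_2$ greedily. As long as fewer than $n_2/2$ are covered, at least $m/4$ uncovered vertices have degree at least $n_2^{0.999}$. Among them is a homogeneous set $J$ of size $n_2^{0.999}$. Either Proposition~\ref{prop:diverse} shows that $G_2$ attains $x$, or $J$ has $n_2^{0.98}$ vertices within distance $n_2^{0.2}$ of a single vertex. In the latter case we add this set to the cover. Once $n_2/2$ vertices are covered, Proposition~\ref{prop:twins} shows that $G_2$ attains $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1) assuming Theorem~\ref{thm:main} and Proposition~\ref{prop:balanced}]
Take $\delta,K$ from Proposition~\ref{prop:balanced} with $\theta=1/2$. Choose $\delta_0\le\min\{\delta,0.01\}/3$ so small that $n\ge2^{1/\delta_0}$ is large. By Theorem~\ref{thm:main} we may assume $x\ge e(G)/2$, and then $x\ge n^2/(6h)$ by Tur\'an's theorem.

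Put $y_0=K(hn^5/\log^2n)^{1/3}$. Delete vertices until the remaining graph $G'$ satisfies $y_0\le e(G')-x\le y_0+n$. Then $G'$ has $m\ge n^{0.99}$ vertices, so $y_0+n\le m^{15/8}$. By \eqref{eq:greedy}, $\nu(R)\ge|R|/h-1\ge m^{-\delta}|R|$ whenever $|R|\ge\sqrt m$. So Proposition~\ref{prop:balanced} applies to $G'$ with $Z=V(G')$.
\end{proof}

\section{Proof discussion and outline}

\subsection{Correcting the error in rounds}
Deleting single vertices brings the number of edges within $n$ of a target $x$. We then reduce the error by exchanging vertices. A \emph{frame} provides a long sequence of small exchanges along which the count must cross $x$. An \emph{absorber} removes what is left of the error exactly. A frame on $O(k)$ vertices can move the count by about $k^{3/2}\log n/\sqrt h$, and this has to exceed $n$. Solving for $k$, and paying up to $n$ edges per deleted vertex, gives the bound in Theorem~\ref{thm:sharp}.

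\subsection{Protecting the later rounds}
The difficulty is that each round changes the effect of the exchanges reserved for later rounds. In Proposition~\ref{prop:balanced} we fix the early rounds first, and only then choose exchanges on which their \emph{total} effect is zero. The Steinitz lemma orders the early moves so that their partial effects stay small too. In Proposition~\ref{prop:thin} the absorber interacts with few vertices, and we avoid those. In Proposition~\ref{prop:diverse} we work inside a homogeneous set, where exchanges do not interact at all. In Proposition~\ref{prop:twins} the graph is close to a blow-up, and the problem becomes one of representing integers by a quadratic polynomial.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains definitions and quoted results. Sections~\ref{sec:switch} and~\ref{sec:frames} construct exchanges and frames. The four propositions are proved in Sections~\ref{sec:balanced}--\ref{sec:homogeneous}, and Theorem~\ref{thm:sharp}(2) in Section~\ref{sec:lower}.

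\section{Preliminaries}\label{sec:prelim}

\subsection{Quoted results}
We use Chernoff bounds for sums of independent bounded or hypergeometric variables (see \cite[Chapter~2]{JLR}) and the Berry--Esseen theorem. We also use the standard fact that a sum of $r$ independent uniform signs is at least $\tau$ with probability $\Omega(e^{-4\tau^2/r})$, for $0\le\tau\le r/4$.

\begin{theorem}[Steinitz lemma, see \cite{GS}]\label{thm:steinitz}
Any finite family of vectors in $[-1,1]^t$ with sum zero can be ordered so that all partial sums lie in $[-t,t]^t$.
\end{theorem}

The next bound is due to Kova\v{c}~\cite[Corollary~2]{Kov}, completing work of Kane and Tao~\cite{KT} and of de Dios Pont, Greenfeld, Ivanisvili and Madrid~\cite{DGIM}.

\begin{theorem}\label{thm:energy}
For $A\su\{0,1\}^r\su\mathbb Z^r$ and $j\ge1$, the equation $a_1+\dots+a_j=a_{j+1}+\dots+a_{2j}$ has at most $|A|^{\log_2\binom{2j}j}$ solutions in $A^{2j}$.
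\end{theorem}

\subsection{Balls}
\begin{lemma}\label{lem:ball}
For $v\in R$, the set $\{u\in R:\dist_R(u,v)\le D\}$ is the union of two sets with $\nu\le D$.
\end{lemma}
\begin{proof}
The non-neighbours of $v$ in this set induce a graph of maximum degree at most $D$. The neighbours of $v$ do so in the complement.
\end{proof}

\subsection{Counts, switches and absorbers}
A \emph{count} is a function $f(S)=e(S)+w(S)+w_0$ on vertex sets, where $w_0$ is a constant. We call $w$ its \emph{weight}. The main examples are $e(S)$, with weight $0$, and $e(G-S)$, with weight $-d$. If $F$ is fixed, then $S\mapsto f(F\cup S)$ is a count on $V(G)\sm F$ with weight $w+d_F$. An average of counts is a count.

A \emph{switch} is a pair $(P,Q)$ of disjoint sets of equal size. Its \emph{profile} is $\lambda=d_Q-d_P$. For $S$ disjoint from $P\cup Q$, its \emph{value} at $S$ is
\begin{equation}\label{eq:value}
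f(S\cup Q)-f(S\cup P)=w(Q)-w(P)+e(Q)-e(P)+\lambda(S).
\end{equation}
To \emph{apply} the switch is to replace $P$ by $Q$, and to \emph{reverse} it is to pass to $(Q,P)$. It is \emph{neutral} for a function $w$ if $w(P)=w(Q)$. Being neutral for $d_T$ means that $\lambda(T)=0$.

An \emph{absorber of range $L$} for $f$ consists of sets $F_0,\dots,F_L$ and a set $R$ disjoint from all of them, such that
\[f(F_i\cup S)=f(F_0\cup S)+i\qquad\text{for all }S\su R\text{ and }0\le i\le L.\]
We call $F_0$ its \emph{base} and $R$ its \emph{field}. Given an absorber, $f$ takes the integer value $x$ as soon as $x-L\le f(F_0\cup S)\le x$ for some $S\su R$. We build absorbers from the trivial one, with $L=0$ and $F_0=\emptyset$, as follows.

\begin{lemma}\label{lem:extend}
Consider an absorber as above, and let $P,Q,T,R'$ be disjoint subsets of $R$. Suppose that $(P,Q)$ is a switch whose profile vanishes on $R'$ and whose value at $F_0\cup T$ is an integer $\ell\in[1,L+1]$. Then there is an absorber of range $L+\ell$ with base $F_0\cup T\cup P$ and field $R'$.
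\end{lemma}
\begin{proof}
Use the sets $F_i\cup T\cup P$ and $F_i\cup T\cup Q$. By \eqref{eq:value}, the switch has value $\ell$ at $F_0\cup T\cup S$ for every $S\su R'$.
\end{proof}

\subsection{Frames}
A \emph{frame} consists of two vertex-disjoint switches $(X,X')$ and $(Y,Y')$, together with bijections $X\to X'$ and $Y\to Y'$. These divide its vertices into \emph{pairs}. The frame has \emph{order} $k$ if $|X|=|Y|=k$. Its \emph{corners} are $X\cup Y$, $X\cup Y'$, $X'\cup Y$ and $X'\cup Y'$, and its \emph{gain} is
\[\Gamma=|e(X,Y)-e(X,Y')-e(X',Y)+e(X',Y')|.\]
To \emph{flip} a pair is to replace one of its vertices by the other.

\begin{lemma}\label{lem:walk}
Let $\bar f$ be the average of a count $f$ over the corners of a frame, and suppose $|x-\bar f|\le\Gamma/4$. Then there are corners $C^-,C^+$ with $f(C^-)\le x\le f(C^+)$. Pass from $C^-$ to $C^+$ by flipping pairs in any order. If each flip changes $f$ by at most $s$, then we meet a set $S$ with $x-s\le f(S)\le x$.
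\end{lemma}
\begin{proof}
We have $f(X\cup Y)-f(X\cup Y')-f(X'\cup Y)+f(X'\cup Y')=\pm\Gamma$. So the averages of $f$ over the two pairs of opposite corners are $\bar f\pm\Gamma/4$. For $S$, take the last set on the walk with $f(S)\le x$.
\end{proof}

\section{Neutral switches}\label{sec:switch}

The pigeonhole principle provides switches that are neutral for several prescribed functions. The following lemma says that they can be chosen with a nontrivial profile.

\begin{lemma}\label{lem:switch}
For every $\gamma>0$ there is $j\in\mathbb N$ such that the following holds for each fixed $t$. Let $M$ be a set of at least $n^\gamma$ vertices whose pairwise distances in $R$ exceed $D\ge\log^3n$. Let $w_1,\dots,w_{10}$ be functions from $M$ to $\mathbb Z\cap[-n,n]$, and let $Z_1,\dots,Z_t$ be vertex sets. Then $M$ contains a switch $(P,Q)$ with $|P|\le j$ which is neutral for $w_1,\dots,w_{10}$ and whose profile
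\begin{enumerate}
\item is nonzero at $D/\log^2n$ or more vertices of $R$, and
\item vanishes on at least a $\frac12(j+1)^{-t}$ fraction of each $Z_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j$ with $\gamma\log_2j\ge24$, and put $m=|M|$. Let $\mathcal N$ be the set of ordered pairs $(P,Q)$ of $j$-subsets of $M$, not necessarily disjoint, with $w_i(P)=w_i(Q)$ for all $i$. By Cauchy--Schwarz,
\[|\mathcal N|\ge\tbinom mj^2(2jn+1)^{-10}\ge m^{2j}n^{-11}.\]
Removing $P\cap Q$ from both sets does not change $d_Q-d_P$. So it suffices to find a pair in $\mathcal N$ satisfying (1) and (2).

Call a pair \emph{degenerate} if it fails (1). Form $R'\su R$ by keeping each vertex with probability $\log^2n/(2D)$. With probability $1-o(1)$, the sets $N(v)\cap R'$ for $v\in M$ are distinct. For each degenerate pair, $d_Q-d_P$ vanishes on $R'$ with probability at least $1/2$. Hence for some $R'$ the sets are distinct and $d_Q-d_P$ vanishes on $R'$ for at least a quarter of the degenerate pairs. Apply Theorem~\ref{thm:energy} to the characteristic vectors of these sets. Since $\binom{2j}j\le4^j/\sqrt j$, the number of degenerate pairs is at most
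\[4m^{2j-\frac12\log_2j}\le4m^{2j}n^{-12}\le4|\mathcal N|/n.\]

We may assume that the $Z_l$ are nonempty. For any $(z_1,\dots,z_t)\in\prod_lZ_l$, the vector $(d_P(z_l))_l$ has at most $(j+1)^t$ possible values. By Cauchy--Schwarz, $d_P$ and $d_Q$ agree at all the $z_l$ for at least a $(j+1)^{-t}$ fraction of $\mathcal N$. Let $\pi_l$ be the fraction of $Z_l$ on which $d_P=d_Q$. Then $\prod_l\pi_l$ has mean at least $(j+1)^{-t}$ over $\mathcal N$. So at least a $\frac12(j+1)^{-t}$ fraction of $\mathcal N$ satisfies (2), and one of these pairs is not degenerate.
\end{proof}

\section{Frames with large gain}\label{sec:frames}

Two disjoint pairs $\{u,v\}$ and $\{z,z'\}$ \emph{interact} if the profile of the switch $(\{u\},\{v\})$ takes different values at $z$ and $z'$. This relation is symmetric.

\begin{lemma}\label{lem:frame}
There is $c_0>0$ such that the following holds. Consider $N$ disjoint pairs of vertices, at least $N/100$ of which interact with at least $qN$ of the others. If $k\le c_0N$ and $qk\ge\log(N/k)$, then some $2k$ of the pairs form a frame of order $k$ and gain at least $c_0k\sqrt{qk\log(N/k)}$.
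\end{lemma}

\begin{proof}
Choose $k$ of the pairs at random and orient them at random, to form $(X,X')$. For a pair $\pi$ with profile $\lambda$, let $\xi_\pi$ be the sum of $\lambda(z)-\lambda(z')$ over the chosen pairs $(z,z')\ne\pi$. Put $\tau=\frac1{16}\sqrt{qk\log(N/k)}\le qk/16$.

Suppose that $\pi$ interacts with at least $qN$ pairs. With probability at least $1/2$, the sum $\xi_\pi$ has at least $qk/2$ nonzero terms. These have absolute value $1$ or $2$, and their signs are independent. At least $qk/4$ of them have the same absolute value, and the rest have nonnegative sum with probability at least $1/2$. Hence $\Pr[|\xi_\pi|\ge\tau]=\Omega((k/N)^{1/16})$.

If $c_0$ is small, the expected number of pairs with $|\xi_\pi|\ge\tau$ is therefore at least $2k$. For a suitable $(X,X')$, take $k$ such pairs that were not chosen, and orient them so that $\xi_\pi\ge\tau$. They form $(Y,Y')$, and the gain is at least $k\tau$.
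\end{proof}

\begin{lemma}\label{lem:homframe}
Fix $\eps>0$. If $\hom(B)\le h$ and $hn^\eps\le k\le|B|n^{-2\eps}$, then $B$ contains a frame of order $k$ and gain $\Omega_\eps(k^{3/2}\log n/\sqrt h)$.
\end{lemma}

\begin{proof}
Put $q=\eps\log n/(500h)$. Since $|B|\ge n^{3\eps}$, the Erd\H{o}s--Szekeres bound gives $q\le1/1000$.

Start with $Z=B$. Suppose that some $Z'\su Z$ has $|Z'|\ge|Z|/10$ and $\nu(Z')\le q|Z|$. Greedily choose $\lfloor1/(40q)\rfloor$ vertices of $Z'$. After each choice discard the chosen vertex and its neighbours if $Z'$ is sparse, or its non-neighbours if $Z'$ is dense. At least $|Z|/20$ vertices of $Z'$ remain, and they become the new $Z$. After $t$ such rounds, the vertices chosen in rounds of the more common type form a homogeneous set of size at least $t/(160q)$. So $t\le160qh$, and throughout we have $|Z|\ge20^{-160qh}|B|\ge|B|n^{-\eps}$. In particular $q|Z|$ is always large.

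Consider the final $Z$. By Lemma~\ref{lem:ball}, each ball of radius $q|Z|$ in $Z$ has fewer than $|Z|/5$ vertices. Also, fewer than $|Z|/10$ vertices of $Z$ have more than $(1-q)|Z|$ neighbours in $Z$. So at least $3/5$ of the pairs $\{u,v\}\su Z$ are \emph{good}, meaning that their profile takes no value more than $(1-q)|Z|$ times on $Z$.

Take a random maximum matching on the set $Z$, and condition on a good pair $\{u,v\}$ belonging to it. Let $M$ be the set of vertices of $Z\sm\{u,v\}$ at which the profile does not take its most common value. Then $q|Z|-2\le|M|\le2|Z|/3$, so each vertex of $M$ is matched outside $M$ with probability at least $1/4$. With probability at least $1/8$ this happens for at least $|M|/8$ vertices, and then $\{u,v\}$ interacts with at least $q|Z|/10$ pairs. Thus some matching satisfies the hypothesis of Lemma~\ref{lem:frame}, with $N=\lfloor|Z|/2\rfloor\ge kn^\eps/3$ and with $q/5$ in place of $q$. That lemma gives the required gain.
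\end{proof}

\section{Exact control in the balanced case}\label{sec:balanced}

This section proves Proposition~\ref{prop:balanced}. Put $\eps=\theta/1000$, $\delta=\eps/1000$ and $k=(hn^2/\log^2n)^{1/3}$, so that
\[hn^{\theta/2}\le k\le n^{1-\theta/3},\qquad k^{3/2}\log n/\sqrt h=n,\qquad Kkn\le y\le n^{2-\theta/4}.\]
We first strengthen Lemma~\ref{lem:switch} inside $Z$.

\begin{claim}\label{clm:efficient}
There is $j=j(\theta)$, and for each $t$ there is $c=c(\theta,t)>0$, such that the following holds. Suppose we are given $R\su Z$ with $|R|\ge n^{1-\eps}$, ten functions $R\to\mathbb Z\cap[-n,n]$, and sets $Z_1,\dots,Z_t$. Then $R$ contains a switch $(P,Q)$ with $|P|\le j$ that is neutral for these functions. Its profile vanishes on at least a $c$ fraction of each $Z_l$, and it equals a constant $p\in[100,j]$ on at least $n^{1-2\eps}$ vertices of $R\sm(P\cup Q)$.
\end{claim}

\begin{proof}
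Let $R'\su Z$ have at least $n^{1-2\eps}$ vertices, and put $D=n^{-2\delta}|R'|/4$. By Lemma~\ref{lem:ball} and the hypothesis on $Z$, each ball of radius $D$ in $R'$ has fewer than $n^{-\delta}|R'|$ vertices. So $R'$ has $n^\delta$ vertices whose pairwise distances in $R'$ exceed $D$. Lemma~\ref{lem:switch} gives a neutral switch in $R'$. After a possible reversal, its profile is positive at $n^{-3\delta}|R'|$ or more other vertices of $R'$.

Do this $100$ times, starting with $R'=R$. Each time, replace $R'$ by this positive region, and replace each $Z_l$ by the part on which the profile vanishes. The union of the $100$ switches has profile at least $100$ on $n^{-300\delta}|R|$ vertices. Take its most common value there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
Let $f(S)=e(G-S)$ and $x=e(G)-y$. By hypothesis, fewer than $n/8$ vertices of $Z$ have degree below $n^{1-2\delta}$. So for some $\Delta\in[n^{1-2\delta},n]$, at least $n/\log^2n$ vertices of $Z$ have degree in $[\Delta,2\Delta]$. We use only these vertices. Put $m=2y/\Delta$, so that $2Kk\le m\le n^{1-\theta/5}$.

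\step{Step 1: An absorber.} We construct an absorber of range $L=2\log^2n$ with $|F_0|\le k$ and $|R|\ge n^{1-\eps/2}$. We use Lemma~\ref{lem:extend} $O(\log\log n)$ times, each time taking $\ell$ as large as allowed. It suffices to show that any $\ell\le L$ can be realized while adding $O(hn^{2\eps})$ vertices to the base and keeping a constant fraction of the field.

Let $w$ be the weight of $f(F_0\cup\cdot)$, which takes values in $[-n,0]$. By pigeonhole, the current field $R$ contains a set $R^*$ of $hn^\eps$ vertices whose weights differ by at most $hn^{2\eps}$. By Lemma~\ref{lem:ball} and \eqref{eq:greedy}, balls of radius $n^\eps/10$ in $R^*$ have fewer than $|R^*|/3$ vertices. So three vertices of $R^*$ have pairwise distances in $R^*$ greater than $n^\eps/10$. Two of them, $u$ and $v$, have the same adjacency to at least a third of $R$. Name them so that the profile of $(\{u\},\{v\})$ equals $1$ on a set $Z_1\su R\sm\{u,v\}$ of size $\Omega(n^\eps)$. It equals $0$ on a set $Z_2\su R\sm\{u,v\}$ of size $\Omega(|R|)$.

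Apply Claim~\ref{clm:efficient} inside $Z_2$, with the function $w$ and the sets $Z_1,Z_2$, to obtain $(P,Q)$. Reverse this switch if $w(v)-w(u)>-\log n$. The switch $(P\cup\{u\},Q\cup\{v\})$ has value $b=w(v)-w(u)+O(1)$ at $F_0$. Its profile is $0$ on $\Omega(|R|)$ vertices of $R$ and $1$ on $\Omega(n^\eps)$ vertices. On $n^{1-2\eps}$ vertices it is $p$, or $-p$ if we reversed.

If we did not reverse then $\ell-b\ge0$, and if we did then $\ell-b\le2L$. In both cases $\ell-b=\pm ps+s'$, with the corresponding sign, for some $0\le s=O(hn^{2\eps})$ and $0\le s'\le2L$. Let $T$ consist of $s$ vertices of profile $\pm p$ and $s'$ vertices of profile $1$. The value at $F_0\cup T$ is then $\ell$, as required.

From now on $w$ is the weight of $f(F_0\cup\cdot)$ for the final base $F_0$. All further sets are chosen inside the final field $R$, disjoint from each other.

\step{Step 2: Two frames.} Choose any set $W$ of $m$ vertices. Next choose $kn^{3\eps}$ vertices whose weights differ by at most $kn^{4\eps}$. By Lemma~\ref{lem:homframe} they contain a frame of order $K_1k$ and gain at least $4n$, where $K_1=K_1(\theta)$ is large. Then choose $kn^{-\eps}$ vertices whose weights differ by at most $k$. They contain a second frame, of order $kn^{-4\eps}$ and gain at least $n^{1-7\eps}$. We set $K=100(K_1+1)$.

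\step{Step 3: Switches at all scales.} Put $a_i=(3/2)^i\log^2n$, and let $t=O(\log n)$ be least with $a_t\ge2m$. Choose a constant $r$ with $j\sum_{l>r}(2/3)^l\le1/20$, and let $c=c(\theta,r)$. For $i=t,t-1,\dots,0$ we choose a switch $(P_i,Q_i)$, with profile $\lambda_i$, and a set $T_i$.

For $0\le l\le r$, let $Z_{i,l}$ be the set of vertices of $R$ at which $\lambda_{i+1},\dots,\lambda_{i+l}$ all vanish. Here profiles with index above $t$ are zero. We maintain $|Z_{i,l}|\ge c^l|R|$. Apply Claim~\ref{clm:efficient} to the unused vertices of $Z_{i,r}$, with the sets $Z_{i,0},\dots,Z_{i,r-1}$. The ten functions are
\[w+\sum_{l>i}d_{T_l},\qquad d_W,\qquad\text{and }d_X\text{ for each of the eight sets $X$ in the two frames.}\]
This gives $(P_i,Q_i)$ and preserves the invariant. Let $T_i$ consist of $\lceil a_i/p\rceil$ unused vertices of $Z_{i,r}$ on which $\lambda_i=p$. Then $\lambda_i(T_i)=a_i+O(1)$. For $i-r\le l<i$ we have $\lambda_i(T_l)=0$, and the sets $T_l$ with $l<i-r$ contribute at most $a_i/20$ in total. So \eqref{eq:value} gives
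\begin{equation}\label{eq:digit}
\text{the value of $(P_i,Q_i)$ at $F_0\cup\textstyle\bigcup_lT_l\cup S$ is in $[0.9a_i,1.1a_i]$ whenever $\lambda_i(S)=O(\log n)$.}
\end{equation}
Put $S_0=F_0\cup\bigcup_i(T_i\cup P_i)$. Since $\sum_i|T_i|\le0.09m+O(\log n)$, the set $S_0$ together with one corner of each frame has at most $m/8$ vertices.

\step{Step 4: Approaching the target.} For $W'\su W$, let $g(W')$ be the average of $f(S_0\cup W'\cup C_1\cup C_2)$ over the corners $C_1,C_2$ of the two frames. Deleting $m/8$ of our vertices removes at most $\Delta m/4<y$ edges, while deleting $W$ removes at least $\Delta m/2=y$. Thus $g(\emptyset)\ge x\ge g(W)$.

The vectors $(\lambda_i(v))_{0\le i\le t}$ for $v\in W$ are bounded and sum to zero. Order $W$ by Theorem~\ref{thm:steinitz}. Some initial segment $W'$ satisfies $|g(W')-x|\le n$, and $\lambda_i(W')=O(\log n)$ for all $i$.

Now apply Lemma~\ref{lem:walk} to the first frame, for the count obtained by averaging $f(S_0\cup W'\cup C_2\cup\cdot)$ over $C_2$. Each flip changes this count by at most $kn^{4\eps}+2m\le n^{1-\theta/6}$. Every $\lambda_i$ sums to zero on every corner, so Theorem~\ref{thm:steinitz} lets us order the flips so that all these sums stay $O(\log n)$. We reach a set $Y_1$ at which the count is within $n^{1-\theta/6}\le n^{1-7\eps}/4$ of $x$.

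Repeat this with the second frame and the count $f(S_0\cup W'\cup Y_1\cup\cdot)$. Now each flip changes the count by at most $k+9m/8\le2m$. We obtain $Y_2$ such that $Y=W'\cup Y_1\cup Y_2$ satisfies
\[0\le x-f(S_0\cup Y)\le2m\le a_t,\qquad\lambda_i(Y)=O(\log n)\quad\text{for all }i.\]

\step{Step 5: Removing the error.} For $i=t,\dots,0$, apply $(P_i,Q_i)$ if the current deficit $x-f$ is at least $1.1a_i$. The other switches contain only $O(\log n)$ vertices, so \eqref{eq:digit} is always valid. If the deficit is in $[0,2a_i]$ before stage $i$, then afterwards it is in $[0,1.1a_i]$, and $1.1a_i\le2a_{i-1}$. At the end it is at most $1.1a_0\le L$, and the absorber removes it.
\end{proof}

\section{Exact control in the thin case}\label{sec:thin}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
It suffices to attain all $x\le(1-2\eta)e(G)$, for $\eta\le1/100$. Put $h=\eps n$ in case (i) and $h=n^{0.999}$ in case (ii). Let $H$ be whichever of $G[B]$ and its complement has the smaller maximum degree.

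\step{Step 1: Regularization.} If deleting at most $|B|/\log^2n$ vertices of $B$ reduces the maximum degree of $H$ by half or more, delete them. This happens $O(\log n)$ times, so only $o(|B|)$ vertices are lost. Write $N=|B|$ for what remains, and $D$ for the maximum degree of $H$. Then $1\le D=O(N/\log^{10}n)$, and
\begin{equation}\label{eq:regular}
\text{after deleting any $N/\log^2n$ vertices, $H$ still has a vertex of degree more than $D/2$.}
\end{equation}
In particular $e(H)\ge DN/(4\log^2n)$. Put $d_0=N/(16h)$. By choosing $\eps$ small, we can make both $d_0$ and $Nd_0/n$ larger than any given function of $\eta$ and $\alpha$.

\step{Step 2: Absorbers.} Let $f(S)$ be either $e(S)$, or $e(G'-S)$ for an induced subgraph $G'$ containing $B$.

\begin{claim}\label{clm:thinabs}
Let $1\le L\le N/\log^7n$, and let $B_0\su B$ have at most $N/\log^3n$ vertices. Then $f$ has an absorber of range $L$, with base $F_0\su B\sm B_0$ and field $R\su B$, such that $|F_0|=O(L\log n)$ and $|B\sm R|\le N/\log^5n$. Moreover, each vertex of $R$ has at most $L/10$ $H$-neighbours in $F_0$.
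\end{claim}

\begin{proof}
Start with the field $B$, and put $s=2\lceil2\log_2n\rceil$. Given the current absorber, use \eqref{eq:regular} to choose $v_1,\dots,v_s$ one at a time. We require that $v_i$ and a set $T_i$ of more than $D/2$ of its $H$-neighbours lie in $R\sm B_0$ and avoid the closed $H$-neighbourhoods of $v_1,\dots,v_{i-1}$. The $v_i$ form a homogeneous set.

Since $\binom s{s/2}>sn+1$, two distinct $(s/2)$-subsets of them have the same sum of current weights. Removing the common part gives a neutral switch $(P,Q)$ with $e(P)=e(Q)$. Let $i$ be the largest index occurring in it. After a possible reversal, its profile is $1$ on $T_i$. It vanishes outside the closed $H$-neighbourhood of $P\cup Q$. So Lemma~\ref{lem:extend} can be used with any admissible $\ell\le\lceil D/2\rceil$, by taking $\ell$ vertices of $T_i$.

We reach range $L$ in at most $\min\{L,O(\log n+L/D)\}$ extensions, each removing at most $s(D+1)$ vertices from the field. Thus $|F_0|=O(L\log n)$, and $O(N/\log^6n)$ vertices are removed in total, which justifies the uses of \eqref{eq:regular}. Finally, remove from the field the at most $10|F_0|D/L=O(D\log n)$ vertices with more than $L/10$ $H$-neighbours in $F_0$.
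\end{proof}

\step{Step 3: Frames.}
\begin{claim}\label{clm:thinframe}
Let $L=N/\log^7n$, let $R^-\su B$ have $N/3$ vertices, and let $w\colon R^-\to[-n,0]$. Then $R^-$ contains a frame of order at most $\eta N/20$ and gain at least $4n$, in which the two vertices of each pair have weights differing by at most $L/2$.
\end{claim}

\begin{proof}
Divide $R^-$ into $O(n/L)$ classes, in each of which $w$ varies by at most $L/2$. In case (ii), some class has at least $n^{0.9998}/\log^8n$ vertices. Lemma~\ref{lem:homframe} with $k=n^{0.9997}$ gives a frame there with gain $\Omega(n^{1.00005})$.

In case (i) there are $O(\log^7n)$ classes. Discard those with fewer than $D\log n$ vertices, and one vertex from each remaining class of odd size. This leaves a set $R'$ of at least $N/4$ vertices. By \eqref{eq:greedy}, at least half of them have degree at least $d_0$ in $H[R']$.

Split each class into pairs uniformly at random. Call an edge of $H[R']$ \emph{clean} if it joins two different pairs and is the only edge of $H$ between them. Those two pairs then interact. Each edge is clean with probability $1-O(1/\log n)$. By Markov's inequality, a vertex of degree at least $d_0$ lies on at least $d_0/2$ clean edges with probability $1-o(1)$. So for some pairing, at least a quarter of the pairs interact with at least $d_0/2$ others. Apply Lemma~\ref{lem:frame} with $q=d_0/(2N)$ and $k=\min\{c_0/8,\eta/20\}N$. The gain is $\Omega_\eta(N\sqrt{d_0})$, which is at least $4n$ if $\eps$ is small.
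\end{proof}

\step{Step 4: Large values.} For an induced subgraph $G'$ containing $B$, let $\Sigma=\Sigma(G')$ be the sum of the $N-N/\log^4n$ smallest $G'$-degrees of vertices in $B$. We show that
\begin{equation}\label{eq:interval}
\text{$G'$ attains every integer $x$ with }e(G')-0.45\Sigma\le x\le e(G')-\eta\Sigma.
\end{equation}
Let $f(S)=e(G'-S)$ and $L=N/\log^7n$. Let $B_0$ consist of the $2N/\log^4n$ vertices of $B$ with the largest degrees. All other vertices of $B$ have degree at most $\Sigma\log^4n/N$. So Claim~\ref{clm:thinabs} gives an absorber whose base has degree sum $o(\Sigma)$.

Let $R^-$ consist of the $N/3$ vertices of its field $R$ with the smallest degrees. Each of these has degree at most $2\Sigma/N$. Apply Claim~\ref{clm:thinframe} with the weight of $f(F_0\cup\cdot)$. The resulting frame has degree sum at most $0.4\eta\Sigma$. Let $W$ be the rest of $R$. Since $R$ has degree sum at least $\Sigma$, deleting $W$ removes at least $0.45\Sigma$ edges. On the other hand, deleting $F_0$ and a corner removes at most $\eta\Sigma$ edges.

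Hence for some $W'\su W$, the average of $f(F_0\cup W'\cup C)$ over the corners $C$ is within $n$ of $x$. Each flip changes $f$ by at most $L/2+D\le L$. Lemma~\ref{lem:walk} and the absorber now give \eqref{eq:interval}.

Delete the vertices outside $B$ one at a time. Then $\Sigma$ never increases, and by \eqref{eq:greedy} it stays at least $Nd_0/2\ge10n$. Given $x\le(1-2\eta)e(G)$, let $G'$ be the last graph in this sequence with $x\le e(G')-\eta\Sigma(G')$. It exists because $\Sigma(G)\le2e(G)$. If $G'\ne G[B]$, then $x\ge e(G')-n-\eta\Sigma(G')$, so \eqref{eq:interval} applies. For $G'=G[B]$ we have $\Sigma=(2-o(1))e(B)$; when $H=G[B]$ this uses the lower bound on $e(H)$. So \eqref{eq:interval} applies unless $x\le e(B)/9$.

By \eqref{eq:AKS} applied to $G[B]$, it remains to treat $\log^{100}n\le x\le e(B)/9$. From now on $f(S)=e(S)$.

\step{Step 5: Small values when $H=G[B]$.} Take an absorber from Claim~\ref{clm:thinabs} with $L=\sqrt x/\log^3n$. Then $e(F_0)\le x$ and $e(R)\ge e(B)/2$. Form $W\su R$ by keeping each vertex with probability $p=\sqrt{2x/e(R)}$. The mean of $e(W)$ is $2x$, so $e(W)>x$ with probability at least $n^{-2}$.

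The lower bound on $e(H)$ gives $pD=O(\sqrt x/\log^4n)=o(L)$. So with probability $1-n^{-\omega(1)}$, all degrees in $G[W]$ are at most $L/2$. Fix $W$ with both properties, and add its vertices to $F_0$ one at a time. Each step adds at most $L$ edges, so at some point the count is in $[x-L,x]$. The absorber finishes this case.

\step{Step 6: Small values when $H$ is the complement of $G[B]$.} Put $k_0=\sqrt{2x}\le N/3$ and $s=5\log n$. Take an absorber from Claim~\ref{clm:thinabs} with $L=k_0/\log^7n$.

A \emph{block} is a bipartite subgraph of $H$ with at most $s$ vertices and with more edges than vertices. Any $6h$ vertices contain a block. Indeed, they are not $5$-colourable in $H$, so they contain a subgraph of minimum degree $5$, and hence a bipartite subgraph of minimum degree $3$. In that subgraph, some three non-backtracking walks of length $\lceil\log_2n\rceil+1$ from a fixed vertex have a common endpoint. This is impossible in a tree or a unicyclic graph, so the union of the three walks is a block.

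Cover all but $6h$ vertices of $R$ by disjoint blocks, and label the sides of each. Greedily form \emph{couples}, each consisting of two blocks with the same side sizes and no $H$-edges between them. At most $s^2(sD+1)$ blocks are left over, so the couples cover at least $0.9N$ vertices. Keep each couple with probability $\min\{1,10k_0/N\}$. By Chernoff bounds, we can arrange that the kept couples cover a set $U$ of at least $2.5k_0$ vertices, and that $H[U]$ has maximum degree at most $L/2$.

Select kept couples with $2k$ vertices in total, where $k=k_0-k_0/\log^3n-O(\log n)$. From each couple, put the two sides of one block into $X$ and $Y$, and the corresponding sides of the other into $X'$ and $Y'$. Choose at random which block plays which role. Consider
\[e_H(X,Y)-e_H(X,Y')-e_H(X',Y)+e_H(X',Y').\]
Edges between different couples contribute zero on average. Edges within couples contribute at least $2k(1+1/s)$. So some choice, with arbitrary bijections, gives a frame with corners of size $k$ and gain $\Gamma\ge2k(1+1/s)$.

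Let $W$ consist of $3k_0/\log^3n$ further vertices of $U$. For each corner $C$ we have $e(F_0\cup C)\le k_0^2/2=x$. With $k'=k+|W|$ we also have $e(C\cup W)\ge k'(k'-1-L)/2\ge x$. Adding one vertex of $W$ adds at most $k+|F_0|+|W|\le\Gamma/2$ edges. So for some $W'\su W$, the average of $e(F_0\cup W'\cup C)$ over the corners is within $\Gamma/4$ of $x$. Each flip changes the count by at most $L/2+L/10$. Lemma~\ref{lem:walk} and the absorber complete the proof.
\end{proof}

\section{Exact control from large homogeneous sets}\label{sec:homogeneous}

\subsection{A homogeneous set with varied neighbourhoods}

\begin{proof}[Proof of Proposition~\ref{prop:diverse}]
Let $f(S)=e(G-S)$ and $x=e(G)-y$. Since $J$ is homogeneous, \eqref{eq:value} shows that a switch inside $J$ has value
\begin{equation}\label{eq:linear}
d(P)-d(Q)+\lambda(S\sm J)
\end{equation}
at $S$. In particular, such switches do not affect each other. Let $j$ be given by Lemma~\ref{lem:switch} for $\gamma=0.01$.

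\step{Step 1: Pairs for adjusting residues.} Put $J_0=J$. For $i=1,\dots,j$, suppose that $|J_{i-1}|=\Omega(|J|)$. Then $\Omega(n^{0.989})$ vertices of $J_{i-1}$ have degrees within $n^{0.99}$ of each other. Two of them, $u_i$ and $v_i$, are at distance more than $n^{0.2}$. Name them so that there is a set $Y_i$ of $j$ vertices outside $J$ that are adjacent to $v_i$ and not to $u_i$. Let $J_i$ be a largest subset of $J_{i-1}\sm\{u_i,v_i\}$ whose vertices all have the same neighbourhood in $Y_i$. The sets $Y_i$ are disjoint, and $|J_j|=\Omega(|J|)$.

\step{Step 2: Coarse switches.} Put $M=n^{0.996}$ and $R=V(G)\sm(J\cup\bigcup_iY_i)$. Any half of $J_j$ contains $n^{0.01}$ vertices at pairwise distance more than $n^{0.2}$, and hence more than $n^{0.2}/2$ in $R$. By repeated use of Lemma~\ref{lem:switch}, we find $M$ disjoint switches in $J_j$ that are neutral for $d$. Each has nonzero profile at $n^{0.19}$ or more vertices of $R$. Call these switches \emph{coarse}.

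Form $T_1\su R$ by keeping each vertex with probability $n^{-0.1}$. For a coarse switch, $\lambda(T_1)$ is a sum of independent bounded variables with variance $\Omega(n^{0.09})$. By Berry--Esseen, $|\lambda(T_1)|\ge n^{0.04}$ with probability $1-o(1)$. Fix $T_1$ so that this holds for at least $M/2$ coarse switches. By Chernoff bounds we may also require that $|T_1|\le2n^{0.9}$, and that any two vertices at distance more than $n^{0.2}/2$ in $R$ are at distance more than $n^{0.2}/4$ in $R\sm T_1$.

\step{Step 3: Fine switches.} In the same way, find $M$ further disjoint switches in $J_j$ that are neutral for both $d$ and $d_{T_1}$, each with nonzero profile at $n^{0.19}$ or more vertices of $R\sm T_1$. For some $D\ge n^{0.19}$, at least $M/\log_2n$ of them have between $D$ and $2D$ such vertices.

Form $T_2\su R\sm T_1$ by keeping each vertex with probability $1/(4D)$. For each of these switches, with probability at least $1/8$ the profile is nonzero at exactly one vertex of $T_2$. So we can fix $T_2$ with $|T_2|\le n^{0.82}$, and an integer $1\le p\le j$, such that at least $M/\log^2n$ of the switches have $\lambda(T_2)=p$ after possible reversals. Call these \emph{fine}.

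For one of the choices $T=T_2$ and $T=T_1\cup T_2$, at least $M/4$ coarse switches have $|\lambda(T)|\ge n^{0.04}/2$. Keep only these, and orient them so that $\lambda(T)>0$. For either choice, the fine switches have value $p$ at $T$.

For $i=j,j-1,\dots,1$, add fewer than $p$ vertices of $Y_i$ to $T$ so that the value of $(\{u_i\},\{v_i\})$ becomes $1$ modulo $p$. This affects neither the pairs of larger index nor the switches in $J_j$. By \eqref{eq:linear}, the pairs have values $O(n^{0.99})$, and the coarse switches have values at most $n^{0.91}$.

\step{Step 4: Reaching the target.} Delete $T$, the vertices $u_i$, and the first set of every coarse and fine switch. This removes $O(Mn)<y$ edges. At least $|J|/2$ vertices of $J$ belong to no switch or pair, and they meet at least $n^{1.998}/4$ edges. Delete them one at a time until the deficit $x-f$ is in $[n,2n]$.

The coarse values sum to at least $Mn^{0.04}/8>2n$. Apply coarse switches until the deficit is in $[n^{0.994},2n^{0.994}]$. Then apply fewer than $p$ of the pairs to make it divisible by $p$. It is still positive and at most $3n^{0.994}<M/\log^2n$, so the fine switches remove it.
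\end{proof}

\subsection{Approximate blow-ups}

\begin{proof}[Proof of Proposition~\ref{prop:twins}]
Call the given homogeneous sets \emph{classes}. Put $t=102$, $s=4t+4$ and $\alpha_0=5^{-2s}/4$.

\step{Step 1: Choosing classes.} Let $C,C'$ be distinct classes, and let $u\in C$. At most $6n^{0.2}$ vertices $z$ distinguish $u$ from a third or more of $C$. Any other neighbour of $u$ is adjacent to at least two thirds of $C$, and any other non-neighbour to at most one third. Vertices of these two kinds are far apart, so they cannot both occur in $C'$. Thus $u$ has at most $6n^{0.2}$ neighbours, or at most $6n^{0.2}$ non-neighbours, in $C'$. The same alternative holds for all vertices of $C$, as they are close to each other. It also holds with $C$ and $C'$ exchanged, by counting edges. We call $(C,C')$ \emph{sparse} or \emph{dense} accordingly.

Any family of classes covering at least $2\alpha_0n$ vertices contains a sparse pair of cliques or a dense pair of independent sets. Otherwise the union of its cliques and the union of its independent sets would both have $\nu\le n^{0.3}$, and one of them would be a thin set of size at least $\alpha_0n$.

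Choose such a pair. Then pass to at least a fifth of the family, so that each of the two chosen classes has the same relation to all remaining classes. Do this $2s$ times. We obtain $s$ pairs $(C_i^+,C_i^-)$ of the same kind. For $l>i$, the classes $C_l^+$ and $C_l^-$ have the same relation to $C_i^+$, and the same relation to $C_i^-$. Put $\sigma=1$ if these classes are cliques, and $\sigma=-1$ otherwise.

\step{Step 2: A quadratic polynomial.} Put $m=n^{0.7}$. One at a time, shrink the chosen classes to $2m$ vertices each, so that every sparse pair becomes empty and every dense pair becomes complete. This is possible because earlier choices exclude only $O(n^{0.9})$ vertices. Only $O(n^{0.9})$ vertices outside these sets have both a neighbour and a non-neighbour in one of them. Delete all such vertices.

Consider the subgraph that keeps $m+y_i$ vertices of $C_i^+$ and $m-y_i$ vertices of $C_i^-$, together with all surviving outside vertices. By Step 1, its number of edges has no cross terms $y_iy_l$, and so equals
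\[f_0+\sum_{i=1}^s(\sigma y_i^2+b_iy_i)\]
for some integers $b_i=O(n)$. At present $f_0\ge e(G)-O(n^{1.9})$, whereas deleting all outside vertices would give $f_0=O(n^{1.4})$. So we can delete outside vertices until $\sigma(x-f_0)=n^{1.2}+O(n)$.

Keeping one vertex fewer in $C_i^+$ changes $f_0$ by $O(n)$ and $b_i$ by $\pm1$. It does not change $b_l$ for $l>i$. Doing this as necessary for $i=4,3,2,1$, we make $b_1,\dots,b_4$ even.

\step{Step 3: Representing $x$.} Group $b_5,\dots,b_s$ into $t$ quaternions $\beta_1,\dots,\beta_t$ with integer coordinates. Consider $t$-tuples of quaternions $\omega_i$ with integer coordinates in $[0,n^{0.01}]$. There are at least $n^{4.08}$ of these, and $\sum_i\omega_i\overline{\beta_i}$ takes $O(n^{4.04})$ values. Subtracting two tuples with the same value gives a nonzero integer tuple with
\[\sum_i\omega_i\overline{\beta_i}=0,\qquad a:=\sum_i|\omega_i|^2=O(n^{0.02}).\]

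Up to an additive constant, the terms with $i\le4$ sum to $\sigma\sum_{i\le4}(y_i+\sigma b_i/2)^2$. By Lagrange's theorem, we can choose $y_1,\dots,y_4\in[0,a)$ so that the count is congruent to $x$ modulo $a$. This changes the count by $O(an)$. So $x$ minus the count is now $\sigma az$, where $z$ is an integer with $0<az\le2n^{1.2}$.

By Lagrange's theorem again, $z=|\zeta|^2$ for a quaternion $\zeta$ with integer coordinates. Let $y_5,\dots,y_s$ be the coordinates of $\zeta\omega_1,\dots,\zeta\omega_t$. Then
\[\sum_{i>4}b_iy_i=\operatorname{Re}\Big(\zeta\sum_i\omega_i\overline{\beta_i}\Big)=0,\qquad\sum_{i>4}y_i^2=az.\]
Since $|y_i|\le2n^{0.6}<m-1$, this describes an induced subgraph, and it has exactly $x$ edges.
\end{proof}

\section{Graphs with an early gap}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Put $b=\max\{2,\lfloor h/(4\log n)\rfloor\}$, so that $b\ge h/(6\log n)$. Let $n'=b\lceil n/b\rceil$, and divide $n'$ vertices into groups of size $b$. Form $H$ by placing an independent uniformly random perfect matching between every two groups. Let $G'$ be the complement of $H$. It is regular of degree $r=n'(1-1/b)\ge n/2$.

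A given set of size $s$ is a clique of $H$ with probability at most $2^{-\binom s2}$. So with probability $1-o(1)$ there is no clique of size $\lceil2\log_2n\rceil$. If $b=2$, the same holds for independent sets, since one of size at least $3$ meets each group at most once. If $b\ge3$, consider a set of size $s=\lceil h\rceil\ge4b\log n$ with $s_i$ vertices in the $i$th group. It is independent with probability at most
\[\exp\Big(-\sum_{i<l}s_is_l/b\Big)\le\exp\big(-s(s-b)/(2b)\big)\le n^{-1.5s}.\]
Hence $\hom(G')<h$ with probability $1-o(1)$.

Put $k=\lfloor c_1(bn^2/\log n)^{1/3}\rfloor$, where $c_1>0$ is a small constant. If $|S|\in\{k,k+1\}$, then $e_H(S)$ is a sum of independent hypergeometric variables, with mean $k^2/(2b)+O(k)$. So it differs from $k^2/(2b)$ by more than $n/10$ with probability at most $\exp(-\Omega(bn^2/k^2))\le n^{-2k}$. By a union bound, we can fix $H$ such that $\hom(G')<h$ and no such set $S$ has so large a deviation.

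Deleting $S$ from $G'$ removes $r|S|-\binom{|S|}2+e_H(S)$ edges. Therefore every $(k+1)$-set removes at least $r-k-n/5\ge2$ more edges than every $k$-set. By monotonicity, some integer $y\ge kn/3$ lies strictly between the numbers removed by sets of size at most $k$ and those removed by larger sets. So $G'$ does not attain $e(G')-y$.

Delete $n'-n<b$ vertices to obtain $G$. It does not attain this value either, and $e(G)\ge e(G')-bn'$. Hence $e(G)-u(G)\ge kn/4=\Omega((hn^5/\log^2n)^{1/3})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS03} N.~Alon, M.~Krivelevich and B.~Sudakov, \emph{Induced subgraphs of prescribed size}, J. Graph Theory \textbf{43} (2003), 239--251.

\bibitem{CFM92} N.~Calkin, A.~Frieze and B.~D. McKay, \emph{On subgraph sizes in random graphs}, Combin. Probab. Comput. \textbf{1} (1992), 123--134.

\bibitem{DGIM} J.~de Dios Pont, R.~Greenfeld, P.~Ivanisvili and J.~Madrid, \emph{Additive energies on discrete cubes}, Discrete Anal. (2023), Paper No.~13.

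\bibitem{Erd47} P.~Erd\H{o}s, \emph{Some remarks on the theory of graphs}, Bull. Amer. Math. Soc. \textbf{53} (1947), 292--294.

\bibitem{Erd92} P.~Erd\H{o}s, \emph{Some of my favourite problems in various branches of combinatorics}, Matematiche (Catania) \textbf{47} (1992), 231--240.

\bibitem{EP} P.~Erd\H{o}s and J.~Pach, \emph{On a quasi-Ramsey problem}, J. Graph Theory \textbf{7} (1983), 137--147.

\bibitem{ESp} P.~Erd\H{o}s and J.~Spencer, \emph{Imbalances in $k$-colorations}, Networks \textbf{1} (1971/72), 379--385.

\bibitem{ES35} P.~Erd\H{o}s and G.~Szekeres, \emph{A combinatorial problem in geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{ES72} P.~Erd\H{o}s and E.~Szemer\'edi, \emph{On a Ramsey type theorem}, Period. Math. Hungar. \textbf{2} (1972), 295--299.

\bibitem{GS} V.~S. Grinberg and S.~V. Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. \textbf{14} (1980), 125--126.

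\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random graphs}, Wiley, New York, 2000.

\bibitem{KT} D.~Kane and T.~Tao, \emph{A bound on partitioning clusters}, Electron. J. Combin. \textbf{24} (2017), Paper No.~2.31.

\bibitem{KW} D.~J. Kleitman and K.~J. Winston, \emph{On the number of graphs without $4$-cycles}, Discrete Math. \textbf{41} (1982), 167--172.

\bibitem{Kov} V.~Kova\v{c}, \emph{On binomial sums, additive energies, and lazy random walks}, J. Math. Anal. Appl. (2023), arXiv:2206.01591.

\bibitem{KSSS} M.~Kwan, A.~Sah, L.~Sauermann and M.~Sawhney, \emph{Anticoncentration in Ramsey graphs and a proof of the Erd\H{o}s--McKay conjecture}, Forum Math. Pi \textbf{11} (2023), e21, arXiv:2208.02874.

\bibitem{KS20} M.~Kwan and B.~Sudakov, \emph{Ramsey graphs induce subgraphs of quadratically many sizes}, Int. Math. Res. Not. IMRN (2020), 1621--1638.

\bibitem{LP} E.~Long and L.~Ploscaru, \emph{A bipartite version of the Erd\H{o}s--McKay conjecture}, Combin. Probab. Comput. \textbf{32} (2023), 465--477.

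\bibitem{NST} B.~Narayanan, J.~Sahasrabudhe and I.~Tomon, \emph{Ramsey graphs induce subgraphs of many different sizes}, Combinatorica \textbf{39} (2019), 215--237.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.

\end{thebibliography}

\end{document}
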